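\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}
\newtheorem{step}{Step}[section]
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sn}{\mathbb{S}^{n-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Scal}{Scal}

\title[Isolated singularities of the Yamabe equation]{The critical dimension for isolated singularities of the Yamabe equation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caffarelli, Gidas and Spruck proved that a nonremovable isolated singularity of the flat Yamabe equation is asymptotic to a Fowler solution. This was extended to arbitrary smooth metrics by Marques in dimensions $n\le5$ and by Xiong--Zhang for $n=6$. We prove that it holds for every smooth metric if and only if $n\le 29$. For each $n\ge30$, we construct smooth metrics carrying solutions that are arbitrarily large near an isolated singularity.
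\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,g)$ is a smooth Riemannian manifold of dimension $n\ge3$, complete or not, with distance $d_g$. We set
$$a:=\frac{n-2}{2},\qquad p:=\frac{n+2}{n-2},\qquad c_n:=\frac{n-2}{4(n-1)},\qquad L_g:=\Delta_g+c_n\Scal_g,$$
where $\Delta_g:=-\dv_g\nabla$. Given $x_0\in M$, we study the solutions of the Yamabe equation
\begin{equation}\label{Y}
L_gu=n(n-2)u^p,\qquad u>0,
\end{equation}
that are smooth in a punctured neighborhood of $x_0$. The model singularities are the \emph{Fowler solutions} on $\rr^n\setminus\{0\}$. These are the radial functions $u_*(r)=r^{-a}w(-\ln r)$, where $w$ is a positive periodic, possibly constant, solution of
\begin{equation}\label{ode}
w''-a^2w+n(n-2)w^p=0.
\end{equation}

\begin{definition}
A solution $u$ of \eqref{Y} has a Fowler singularity at $x_0$ if there are a Fowler solution $u_*$ and $\gamma>0$ such that
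$$u(x)=\big(1+O(d_g(x,x_0)^\gamma)\big)\,u_*(d_g(x,x_0))\quad\hbox{as }x\to x_0.$$
\end{definition}

The problem is to decide whether every nonremovable isolated singularity is of this type. The following cases are known.

\begin{theo}[Flat metrics and low dimensions]\label{known}
An isolated singularity $x_0$ of \eqref{Y} is removable or Fowler in each of these cases:
\begin{itemize}
\item $g$ is conformally flat near $x_0$ (Caffarelli--Gidas--Spruck \cite{CGS}, Korevaar--Mazzeo--Pacard--Schoen \cite{KMPS});
\item $n\le5$ (Marques \cite{M}) or $n=6$ (Xiong--Zhang \cite{XZ});
\item $n\le24$ and $g$ is flat to order $\frac{n-2}{2}$ at $x_0$ (Han--Xiong--Zhang \cite{HXZ}).
\end{itemize}
\end{theo}

For $n\ge7$, the last condition forces the Weyl tensor to vanish at $x_0$. To our knowledge, the case of a general metric has remained open in every dimension $n\ge7$. We settle it.

\begin{theo}[The case $n\le29$]\label{main}
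Let $u$ solve \eqref{Y} in a punctured neighborhood of $x_0$. If $3\le n\le29$, then either $u$ extends smoothly across $x_0$ or it has a Fowler singularity at $x_0$. The same holds for $n\ge30$ if the Weyl tensor does not vanish at $x_0$.
\end{theo}

\begin{theo}[The case $n\ge30$]\label{counter}
Let $n\ge30$ and let $\varphi:(0,1)\to(0,+\infty)$ be continuous. There are a smooth metric $g$ on $\rr^n$, Euclidean to infinite order at $0$, and a solution $u$ of \eqref{Y} in $B_1\setminus\{0\}$ such that
$$\limsup_{x\to0}\frac{u(x)}{\varphi(|x|)}=+\infty.$$
\end{theo}

Theorem \ref{main} is the combination of two statements. The first is an upper bound, which holds for singular sets much larger than a point. For the flat metric, such a bound goes back to Chen--Lin \cite{CL}.

\begin{theo}\label{upper}
Let $K\subset M$ be compact and let $m>0$. Assume that $n\le29$, or that the Weyl tensor vanishes nowhere on $K$. There is $C>0$ with the following property. If $\Gamma\subset M$ is a closed set of zero $H^1$-capacity, possibly empty, and $u\ge m$ solves \eqref{Y} in $M\setminus\Gamma$, then
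$$u(x)\le C\min\{1,d_g(x,\Gamma)\}^{-a}\quad\hbox{for all }x\in K\setminus\Gamma.$$
\end{theo}

\begin{theo}\label{alt}
Let $n\ge3$ be arbitrary. Let $u$ solve \eqref{Y} in a punctured neighborhood of $x_0$, with $u\le Cd_g(\cdot,x_0)^{-a}$. Then the singularity is removable or Fowler.
\end{theo}

We follow the scheme by which Cheikh Ali \cite{CA} identified the second best Hardy--Sobolev constant in the absence of extremals, and which has its roots in Druet--Hebey--Robert \cite{DHR}. A concentrating sequence is first bounded by a bubble, using a barrier modelled on the Green's function. That bound is then inserted in a Pohozaev identity, where a curvature term competes with the influence of the region outside the bubble. In our problem the pointwise bound is false, since $u$ is singular close to the bubble. We therefore impose it, replacing $u$ by its minimum with the barrier. This adds a nonnegative measure to the equation, and the measure enters the Pohozaev identity with a favorable sign. No information on the other bubbles is needed.

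The curvature term is the quadratic form of Khuri--Marques--Schoen \cite{KMS}. They used it to prove compactness for the Yamabe problem when $n\le24$, and compactness fails for $n\ge25$ by Brendle \cite{B2} and Brendle--Marques \cite{BM}. Our threshold is different for the following reason. A singular solution is bounded below, so a bubble of scale $\mu$ interacts with it at order at least $\mu^{(n-2)/2}$. The Taylor term of degree $s$ of the metric contributes at most $\mu^{2s}$. Hence only the degrees $s\le\frac{n-2}4$ matter, against $s\le\frac{n-2}{2}$ in \cite{KMS}. On this smaller space the form can be computed by hand. It stops being definite when
$$n^3-42n^2+416n-1152$$
changes sign, between $n=29$ and $n=30$. The metrics in Theorem \ref{counter} are built from tensors of the type introduced in \cite{B2,BM}. Arbitrarily large solutions were obtained earlier by Taliaferro--Zhang \cite{TZ} for the flat equation with a nonconstant prescribed curvature.

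Section \ref{s2} expands the equation around a bubble, and Section \ref{s3} contains the truncation argument. The curvature term is computed in Section \ref{s4}. The theorems are proved in Sections \ref{s5} to \ref{s7}. The Appendix treats solutions that satisfy two-sided bounds.

\section{Preliminary blow-up analysis}\label{s2}

We write $\Delta=-\sum\partial_i^2$ on $\rr^n$, and $A\asymp B$ when $A/B$ stays between two positive constants. We pass to subsequences without relabeling. Let $\D$ be the completion of $C_c^\infty(\rr^n)$ for $\|\phi\|:=\|\nabla\phi\|_2$, and let $(\D',\|\cdot\|_*)$ be its dual. For $z=(\xi,\lambda)\in\rr^n\times(0,+\infty)$ we set
$$U_z(y):=\Big(\frac{\lambda}{\lambda^2+|y-\xi|^2}\Big)^a,\qquad A_z:=\Delta-n(n+2)U_z^{p-1},$$
and we write $U$ and $A$ when $z=(0,1)$. By \cite{CGS}, every solution of the flat equation \eqref{Y} on $\rr^n\setminus\{0\}$ is some $U_z$ or a Fowler solution. The operator $A_z:\D\to\D'$ is Fredholm, and its kernel is spanned by the components of $\nabla_zU_z$, see \cite{BE}.

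\subsection*{Normalized charts}
Let $\V_s$ be the space of symmetric trace-free matrices $H(y)$ whose entries are homogeneous polynomials of degree $s$ and which satisfy $H(y)y=0$. We set
$$\kappa:=\frac{n-2}{4},\qquad \V:=\bigoplus_{2\le s\le\kappa}\V_s,$$
and fix a norm $|\cdot|$ on $\V$. Note that $\V=\{0\}$ for $n\le9$.

Take conformal normal coordinates of high order at a point \cite{LP}, and multiply the metric by the power $-1/n$ of its determinant. This gives a chart in which $g$ is conformal to $e^h$, where $h$ is symmetric and trace-free, $h(x)=O(|x|^2)$, and the Taylor polynomial of $h$ of order $\lfloor\kappa\rfloor$ belongs to $\V$. The conformal factor equals $1$ at the center. When the center ranges over a compact set, these charts are defined on a fixed ball and all the data are bounded in every $C^k$. We call them \emph{normalized charts}. In such a chart we replace $g$ by $e^h$, using the conformal invariance of \eqref{Y}.

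\subsection*{The reduced energy}
For a symmetric trace-free field $h$ on $\rr^n$, let
$$[h](y):=\sum_{j=0}^2(1+|y|)^j|\partial^jh(y)|.$$
The metric $e^h$ has volume element $dy$. When $|h|\le1$, the expansion of the scalar curvature given in \cite{B2} yields $L_{e^h}=\Delta+L_1(h)+L_2(h)+L_3(h)$, where
\begin{align*}
\langle L_1(h)\phi,\psi\rangle&=\int\big(-h_{ij}\partial_i\phi\,\partial_j\psi+c_n\,\partial_{ij}h_{ij}\,\phi\psi\big),\\
\langle L_2(h)\phi,\psi\rangle&=\int\big(\tfrac12h_{il}h_{jl}\partial_i\phi\,\partial_j\psi+c_nR_2(h)\phi\psi\big),\\
R_2(h)&=-\partial_i(h_{il}\partial_kh_{kl})+\tfrac12|\dv h|^2-\tfrac14|\partial h|^2,
\end{align*}
and, for $k=1,2,3$, the integrand of $\langle L_k(h)\phi,\psi\rangle$ is bounded by
\begin{equation}\label{Lk}
C\,[h]^k\Big(|\nabla\phi|+\frac{|\phi|}{1+|y|}\Big)\Big(|\nabla\psi|+\frac{|\psi|}{1+|y|}\Big).
\end{equation}
We always use \eqref{Lk} together with Hardy's inequality and with the fact that $(1+|y|)^{\kappa+1-n}\in L^2(\rr^n)$.

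Let $H$ be symmetric and trace-free with $[H]\le C(1+|y|)^\kappa$. Then $L_1(H)U_z\in\D'$. The matrix $c_n\partial_{ij}(U_z^2)-\partial_iU_z\partial_jU_z$ is a multiple of the identity, so $\langle L_1(H)U_z,U_z\rangle=0$ for all $z$. Differentiating in $z$, we get
\begin{equation}\label{first}
\langle L_1(H)U_z,\nabla_zU_z\rangle=0.
\end{equation}
Hence there is a unique $\psi_z\in\D$, orthogonal to $\ker A_z$, with $A_z\psi_z=-L_1(H)U_z$. As in Ambrosetti--Malchiodi \cite{AM} and Brendle \cite{B2}, we define
$$F_H(z):=\langle L_2(H)U_z,U_z\rangle+2\langle L_1(H)U_z,\psi_z\rangle+\langle A_z\psi_z,\psi_z\rangle.$$
This is quadratic in $H$ and smooth in $z$, and
\begin{equation}\label{scal}
F_H(tz)=F_{H(t\,\cdot)}(z)\quad\hbox{for }t>0.
\end{equation}
The expression defining $F_H$ is stationary with respect to $\psi_z$. Therefore, with $Z=\partial_{z_i}U_z$,
\begin{equation}\label{dF}
\tfrac12\partial_{z_i}F_H(z)=\langle L_2(H)U_z,Z\rangle+\langle L_1(H)Z,\psi_z\rangle-\tfrac{n(n+2)(p-1)}2\int U_z^{p-2}Z\psi_z^2.
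\end{equation}

\begin{prop}\label{expand}
Let $\delta_\al\to0^+$, and let $g_\al=e^{h_\al}$ be metrics on $\rr^n$ with $h_\al$ trace-free and
\begin{equation}\label{hyp}
\sup\,[h_\al]\to0,\qquad[h_\al]\le C\delta_\al(1+|y|)^\kappa,\qquad h_\al/\delta_\al\to H\hbox{ in }C^2_{loc}.
\end{equation}
Let $v_\al\to U_z$ in $\D$ and set $f_\al:=L_{g_\al}v_\al-n(n-2)(v_\al)_+^p$. Assume that $f_\al/\delta_\al$ converges weakly in $\D'$ to $U_z^{p-1}Y$ for some $Y\in\ker A_z$. Then there are $z_\al\to z$ such that
$$\delta_\al^{-2}\langle f_\al,\nabla_zU_{z_\al}\rangle\to\tfrac12\nabla F_H(z).$$
\end{prop}

\begin{proof}
By locally minimizing the distance to the family of bubbles, we find $z_\al\to z$ such that $\phi_\al:=v_\al-U_{z_\al}$ is orthogonal to $\ker A_{z_\al}$. Writing $U_\al=U_{z_\al}$, we have
\begin{equation}\label{eqphi}
f_\al=A_{z_\al}\phi_\al+(L_{g_\al}-\Delta)(U_\al+\phi_\al)-N_\al,
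\end{equation}
where $N_\al:=n(n-2)\big((U_\al+\phi_\al)_+^p-U_\al^p-pU_\al^{p-1}\phi_\al\big)$ satisfies $\|N_\al\|_*=o(\|\phi_\al\|)$.

Let $Z_\al:=\partial_{z_i}U_{z_\al}$ and $Z:=\partial_{z_i}U_z$. By \eqref{Lk} and \eqref{hyp}, $L_{g_\al}-\Delta\to0$ in operator norm. By dominated convergence,
\begin{equation}\label{strong}
\delta_\al^{-1}(L_{g_\al}-\Delta)U_\al\to L_1(H)U_z,\qquad\delta_\al^{-1}(L_{g_\al}-\Delta)Z_\al\to L_1(H)Z
\end{equation}
strongly in $\D'$. So \eqref{eqphi} gives $\|\phi_\al\|=O(\delta_\al)$. Any weak limit $\psi$ of $\phi_\al/\delta_\al$ is orthogonal to $\ker A_z$ and solves $A_z\psi+L_1(H)U_z=U_z^{p-1}Y$. Pairing with $Y$ and using \eqref{first}, we find $Y=0$. Thus $\phi_\al/\delta_\al\rightharpoonup\psi_z$.

We now pair \eqref{eqphi} with $\delta_\al^{-2}Z_\al$. The term $A_{z_\al}\phi_\al$ drops out. By \eqref{first} applied to $h_\al$, and by \eqref{Lk} and \eqref{hyp},
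$$\delta_\al^{-2}\langle(L_{g_\al}-\Delta)U_\al,Z_\al\rangle\to\langle L_2(H)U_z,Z\rangle.$$
By symmetry and \eqref{strong}, $\delta_\al^{-2}\langle(L_{g_\al}-\Delta)\phi_\al,Z_\al\rangle\to\langle L_1(H)Z,\psi_z\rangle$. Finally,
$$|N_\al Z_\al|\le C\big(U^{p-1}\phi_\al^2+|\phi_\al|^{p+1}\big).$$
Here $\int|\phi_\al|^{p+1}=o(\delta_\al^2)$, and $\D$ embeds compactly in $L^2(U^{p-1}dy)$. The generalized dominated convergence theorem gives
$$\delta_\al^{-2}\int N_\al Z_\al\to\tfrac{n(n+2)(p-1)}2\int U_z^{p-2}Z\psi_z^2.$$
We conclude with \eqref{dF}.
\end{proof}

\section{Truncation and Pohozaev identity}\label{s3}

Let $e^{k_\al}$ be the metrics given by normalized charts whose centers stay in a compact set, and let $H_\al\in\V$ be the Taylor polynomial of $k_\al$. Let $\mu_\al,\rho_\al,\sigma_\al>0$ satisfy
\begin{equation}\label{H0}
\rho_\al\to+\infty,\qquad\mu_\al\rho_\al^2\le C,\qquad\sigma_\al\rho_\al\to0.
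\end{equation}
Let $u_\al$ solve \eqref{Y} for the metric $e^{k_\al(\mu_\al\cdot)}$ in $B_{2\rho_\al}\setminus\Gamma_\al$, where $\Gamma_\al$ is closed and has zero capacity. We assume that, for each $R$, the set $\Gamma_\al$ misses $\{\sigma_\al\le|y|\le R\}$ for large $\al$. We also assume that, for some $z=(\xi,1)$,
\begin{gather}
u_\al\le C\hbox{ in }B_1\setminus B_{\sigma_\al},\qquad u_\al\to U_z\hbox{ in }C^2_{loc}(\rr^n\setminus\{0\}),\label{H1}\\
u_\al\ge5\rho_\al^{2-n}\hbox{ in }B_{2\rho_\al}\setminus(B_{\rho_\al}\cup\Gamma_\al).\label{H2}
\end{gather}

\begin{prop}\label{sign}
Along a subsequence, $H_\al\ne0$ and $H_\al(\mu_\al\cdot)/|H_\al(\mu_\al\cdot)|$ converges to some $H\in\V$ such that $z\cdot\nabla F_H(z)\ge0$.
\end{prop}

The proof takes four steps. Fix a cutoff $0\le\chi\le1$ equal to $1$ on $B_2$ and supported in $B_3$. Set $h_\al(y):=\chi(y/\rho_\al)k_\al(\mu_\al y)$ and $g_\al:=e^{h_\al}$. Then
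\begin{equation}\label{hsmall}
[h_\al]\le C\mu_\al^2(1+|y|)^2\,\mathbf 1_{B_{3\rho_\al}},
\end{equation}
so $\sup[h_\al]\to0$. In particular $L_{g_\al}$ is uniformly coercive on $\D$ and satisfies the maximum principle there. With $r=|y|$, we define
$$W_\al:=2\big(r^{2-n}-r^{1-n}+\rho_\al^{-1/4}r^{9/4-n}\big),\qquad E_\al:=r^{-n}\big(r^{-1}+(r/\rho_\al)^{1/4}\big).$$

\begin{step}\label{barrier}
There is $R_0>1$ such that, for large $\al$,
$$W_\al\ge\tfrac32U_z\quad\hbox{and}\quad L_{g_\al}W_\al-n(n-2)W_\al^p\asymp E_\al\quad\hbox{on }\{r\ge R_0\}.$$
\end{step}

\begin{proof}[Proof of Step \ref{barrier}]
The first inequality holds because $r^{n-2}U_z\to1$ at infinity. Next,
$$\Delta W_\al=2(n-1)r^{-n-1}+\tfrac12(n-\tfrac94)\rho_\al^{-1/4}r^{1/4-n}\asymp E_\al.$$
Since $p\le5$, we have $W_\al^p\le Cr^{-1}E_\al$. By \eqref{hsmall}, $|(L_{g_\al}-\Delta)W_\al|\le C(\mu_\al\rho_\al)^2E_\al$, and $\mu_\al\rho_\al\to0$.
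\end{proof}

For each fixed $R$, we have $u_\al<W_\al$ on $\{R_0\le r\le R\}$ for large $\al$. By \eqref{H2}, $W_\al<u_\al$ on $\{\rho_\al\le r<2\rho_\al\}\setminus\Gamma_\al$. We define the truncated function
$$v_\al:=\begin{cases}(1-\chi(y/\sigma_\al))\,u_\al&\hbox{if }r\le R_0,\\ \min\{u_\al,W_\al\}&\hbox{if }R_0\le r\le\rho_\al,\\ W_\al&\hbox{if }r\ge\rho_\al.\end{cases}$$
By construction, it satisfies the bubble bound $v_\al\le CU$ in $B_{\rho_\al}$.

\begin{step}\label{trunc}
We have $v_\al\to U_z$ in $\D$, and
\begin{equation}\label{eqv}
L_{g_\al}v_\al-n(n-2)v_\al^p=\nu_\al+\theta_\al.
\end{equation}
Here $\nu_\al$ is a nonnegative measure whose support leaves every compact set and whose density on $\{r>\rho_\al\}$ is comparable to $E_\al$. Moreover
\begin{equation}\label{theta}
\|\theta_\al\|_*^2+\|\theta_\al\|_{L^1}=o(\rho_\al^{2-n}).
\end{equation}
\end{step}

\begin{proof}[Proof of Step \ref{trunc}]
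By \eqref{H1} and interior estimates, $|\nabla v_\al|\le C/r$ in $B_1$, and the error created by the inner cutoff satisfies $|\theta_\al|\le C\sigma_\al^{-2}\mathbf 1_{B_{3\sigma_\al}}$. Since $L^{2n/(n+2)}\subset\D'$, the left side of \eqref{theta} is $O(\sigma_\al^{n-2})$. So \eqref{theta} follows from \eqref{H0}.

A minimum of two supersolutions is a supersolution. Hence
\begin{equation}\label{super}
L_{g_\al}v_\al\ge n(n-2)v_\al^p
\end{equation}
weakly in $\{r>R_0\}\setminus\Gamma_\al$. Let $\zeta$ be smooth and compactly supported in $\{R<r<8R\}\setminus\Gamma_\al$, with $R\ge R_0$, and let $S$ be the supremum of $W_\al$ on this annulus. Testing \eqref{super} with $(S-v_\al)\zeta^2$ gives
$$\int\zeta^2|\nabla v_\al|^2\le CS^2\int\big(|\nabla\zeta|^2+R^{-2}\zeta^2\big).$$
As $\Gamma_\al$ has zero capacity, it follows that $v_\al\in H^1_{loc}$, and that both this estimate and \eqref{super} hold across $\Gamma_\al$. Summing over dyadic annuli, we get
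$$\int_{r>2R}|\nabla v_\al|^2\le CR^{5/2-n}$$
uniformly in $\al$. With \eqref{H1} and the gradient bound in $B_1$, this proves that $v_\al\to U_z$ in $\D$. The properties of $\nu_\al$ follow from \eqref{super}, Step \ref{barrier} and the definition of $v_\al$.
\end{proof}

\begin{step}\label{mass}
Let $\varepsilon_\al:=\int U\,d\nu_\al$. Then
$$\varepsilon_\al\to0,\qquad\mu_\al^{2\kappa}\le C\rho_\al^{2-n}\le C'\varepsilon_\al,\qquad\|\nu_\al\|_*^2\le C\varepsilon_\al.$$
\end{step}

\begin{proof}[Proof of Step \ref{mass}]
By Step \ref{trunc}, $\nu_\al\to0$ in $\D'$, so $\varepsilon_\al\to0$. The integrals of $UE_\al$ and of $W_\al E_\al$ over $\{r>\rho_\al\}$ are both comparable to $\rho_\al^{2-n}$. With \eqref{H0}, this gives the second assertion. Since $W_\al\le CU$ for $R_0\le r\le\rho_\al$, it also gives
$$\langle\nu_\al,v_\al\rangle\le\int W_\al\,d\nu_\al\le C\varepsilon_\al.$$
By \eqref{eqv} and the maximum principle, $L_{g_\al}^{-1}(\nu_\al+\theta_\al)\le v_\al$. Since $\nu_\al\ge0$, we obtain
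$$c\|\nu_\al\|_*^2\le\langle\nu_\al,L_{g_\al}^{-1}\nu_\al\rangle\le C\varepsilon_\al+C\|\nu_\al\|_*\|\theta_\al\|_*.$$
We conclude with \eqref{theta}.
\end{proof}

\begin{step}\label{poho}
Proposition \ref{sign} holds.
\end{step}

\begin{proof}[Proof of Step \ref{poho}]
Define $\delta_\al>0$ by $\delta_\al^2:=\varepsilon_\al+|H_\al(\mu_\al\cdot)|^2$. Then $\delta_\al\to0$, and we may assume that $H_\al(\mu_\al\cdot)/\delta_\al\to H\in\V$. On $B_{3\rho_\al}$, Taylor's formula and Step \ref{mass} give
$$[(k_\al-H_\al)(\mu_\al\cdot)]=o\big(\mu_\al^\kappa\big)(1+|y|)^\kappa=o(\delta_\al)(1+|y|)^\kappa.$$
So \eqref{hyp} holds. The sequence $\nu_\al/\delta_\al$ is bounded in $\D'$ and its support escapes to infinity, so it converges weakly to $0$. Also $\theta_\al/\delta_\al\to0$. Thus Proposition \ref{expand} applies.

We use it with the Pohozaev multiplier. For $z_\al=(\xi_\al,\lambda_\al)$, this is
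$$z_\al\cdot\nabla_zU_{z_\al}=-\big(y\cdot\nabla U_{z_\al}+aU_{z_\al}\big)=aU_{z_\al}\frac{|y|^2-|z_\al|^2}{\lambda_\al^2+|y-\xi_\al|^2}.$$
It is bounded, and it is at least $\frac a2U$ on the support of $\nu_\al$ for large $\al$. Using \eqref{theta}, we get
$$\tfrac12\,z\cdot\nabla F_H(z)\ge\frac a2\lim\frac{\varepsilon_\al}{\delta_\al^2}=\frac a2\big(1-|H|^2\big)\ge0.$$
In particular $H\ne0$. It remains to divide $H$ by $|H|$.
\end{proof}

\section{The sign of the curvature term}\label{s4}

We begin with homogeneous tensors. The next statement is a qualitative form of an estimate of Brendle \cite{B1}.

\begin{prop}\label{homog}
If $2\le s\le\kappa$ and $H\in\V_s\setminus\{0\}$, then $z\cdot\nabla F_H(z)=2sF_H(z)<0$ for all $z$.
\end{prop}

\begin{proof}
The equality follows from \eqref{scal}. Consider the action
$$\mathcal S(\hat g):=\int\big(c_n\Scal_{\hat g}-(n-2)^2\big)\,dv_{\hat g}.$$
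For $\hat g=v^{p-1}e^h$, it equals $\langle L_{e^h}v,v\rangle-(n-2)^2\int v^{p+1}$. The round metric $g_z=U_z^{p-1}dy^2$ is a critical point of $\mathcal S$. Let $k:=U_z^{p-1}H$, and let $k^{TT}$ be its transverse traceless part on the sphere.

Suppose for a moment that $H$ is replaced by a smooth compactly supported trace-free field. Then $F_H(z)$ is the stationary value, with respect to the function $\phi$, of half the Hessian of $\mathcal S$ in the direction $k+\phi g_z$. Lie derivatives of $g_z$ lie in the kernel of this Hessian, and conformal directions are orthogonal to transverse traceless ones for it. The second variation formula \cite[Theorem 4.60]{Be}, with sectional curvature $4$, therefore gives
$$F_H(z)=-\frac{c_n}4\int\big(|\nabla k^{TT}|^2+8|k^{TT}|^2\big)\,dv_{g_z}.$$
We apply this to $\chi(y/R)H$ and let $R\to+\infty$. Since $s<a$, the corresponding tensors converge in $H^1$ on the sphere, and the formula holds for $H$ itself.

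If $F_H(z)=0$, then $k^{TT}=0$. Hence $H_{ij}=\partial_iX_j+\partial_jX_i-\phi\delta_{ij}$ on $\rr^n$, with $\phi=\frac2n\dv X$, and $X$ is smooth by elliptic regularity. Taking Taylor coefficients at $0$, we may assume that $X$ is a homogeneous polynomial of degree $s+1$. With $q:=y\cdot X$, the condition $Hy=0$ reads $\nabla q+sX=\phi y$. Its scalar product with $y$ gives $(2s+2)q=|y|^2\phi$. Its divergence then gives
$$-\Delta(|y|^2\phi)+(s+1)\big((s-2)(n-2)-4\big)\phi=0.$$
On homogeneous polynomials of degree $s$, the eigenvalues of $\phi\mapsto-\Delta(|y|^2\phi)$ are at least $2n+4s>4(s+1)$. So $\phi=0$, then $q=0$ and $X=0$. This contradicts $H\neq0$.
\end{proof}

We now recall the decomposition of trace-free symmetric $2$-tensors on $\sn$, see \cite{RO}. Only $n\ge10$ is relevant. These tensors split orthogonally into pairwise inequivalent irreducible $O(n)$-modules $\mathsf T_l$, $\mathsf V_l$, $\mathsf S_l$, with $l\ge2$:
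\begin{itemize}
\item $\mathsf T_l$ consists of the divergence-free tensors whose Cartesian components are spherical harmonics of degree $l$;
\item $\mathsf V_l$ consists of the symmetrized derivatives of the divergence-free tangent fields whose Cartesian components are spherical harmonics of degree $l$;
\item $\mathsf S_l$ consists of the trace-free Hessians of the spherical harmonics of degree $l$.
\end{itemize}
With $\Lambda_l:=l(l+n-2)$ and $\|T\|_2=1$, one has:
$$\begin{array}{c|ccc}
&\|\nabla T\|_2^2&\|\dv T\|_2^2&\|\dv\dv T\|_2^2\\ \hline
\mathsf T_l&\Lambda_l-2&0&0\\
\mathsf V_l&\Lambda_l-n-1&\frac12(\Lambda_l-n+1)&0\\
\mathsf S_l&\Lambda_l-2n+2&\frac{n-2}{n-1}(\Lambda_l-n+1)&\frac{n-2}{n-1}\Lambda_l(\Lambda_l-n+1)
\end{array}$$
We write $r^sT$ for the $s$-homogeneous extension of $T$ to $\rr^n$.

\begin{prop}\label{form}
If $n\le29$, then $\partial_\lambda F_H(0,1)<0$ for all $H\in\V\setminus\{0\}$. If $n\ge30$ and $T\in\mathsf T_2\setminus\{0\}$, then $\partial_\lambda F_H(0,1)>0$ for some $H=(x_2r^2+x_4r^4+x_6r^6)T$ with $x_s\in\rr$.
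\end{prop}

We first split the form into blocks, as is done in \cite{KMS}. Let
\begin{equation}\label{bk}
b_k:=\int_0^\infty\frac{r^{k+n-3}}{(1+r^2)^{n-2}}\,dr,\qquad\hbox{so that}\qquad\frac{b_{k+2}}{b_k}=\frac{n-2+k}{n-4-k}.
\end{equation}
For $H\in\V$ we have $H\nabla U=0$. With $\Theta:=(\partial_{ij}H_{ij})U$, this gives
$$-\frac4{c_n}F_H(0,1)=\int\big(|\partial H|^2-2|\dv H|^2\big)U^2+4c_n\langle\Theta,A^{-1}\Theta\rangle.$$
In polar coordinates,
$$\partial(r^sT)\cdot\partial(r^tT')=r^{s+t-2}\big((st+2)\,T\cdot T'+\nabla T\cdot\nabla T'\big),$$
while $\dv(r^sT)=r^{s-1}\dv T$ and $\dv\dv(r^sT)=r^{s-2}\dv\dv T$.

By \eqref{scal} and $O(n)$-invariance, the form $-\frac4{c_n}\partial_\lambda F_H(0,1)$ is therefore a direct sum of copies of the matrices $\big((s+t)B_{st}\big)$, one matrix for each module. The indices run over the degrees $s\le\kappa$ for which the module occurs in $\V_s$. From the table,
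\begin{align}
B_{st}&=(st+\Lambda_l)\,b_{s+t}\ \hbox{ for }\mathsf T_l,\qquad B_{st}=st\,b_{s+t}\ \hbox{ for }\mathsf V_l,\label{BTV}\\
B_{st}&=\Big(st-\frac{2n(n-3)}{n-1}\Big)b_{s+t}+\frac{2n(n+1)(n-2)^2}{(n-1)^2}\,J_{st}\ \hbox{ for }\mathsf S_2.\label{BS}
\end{align}
Here $J_{st}:=\langle r^{s-4}PU,A^{-1}(r^{t-4}PU)\rangle$, where $P$ is a homogeneous harmonic quadratic polynomial of unit norm in $L^2(\sn)$.

If $H\in\V_s$, then $H$, $\dv H$ and $\dv\dv H$ are homogeneous polynomials of degrees $s$, $s-1$ and $s-2$. So $\mathsf T_l$, $\mathsf V_l$, $\mathsf S_l$ can occur in $\V_s$ only if, respectively, $s-l$, $s-l-1$, $s-l-2$ is a nonnegative even integer. For $n\le29$ we have $s\le6$, and $s=6$ requires $n\ge26$. All diagonal entries are positive by Proposition \ref{homog}. The blocks of size larger than one are covered by the next three steps, which complete the proof of Proposition \ref{form}.

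\begin{step}\label{two}
For $n\le29$, the matrices with indices $\{s,s+2\}$ associated with $\mathsf T_l$ or $\mathsf V_l$ are positive definite.
\end{step}

\begin{proof}[Proof of Step \ref{two}]
For $\omega\ge0$ we have $(s^2+\omega)(t^2+\omega)\ge(st+\omega)^2$. By \eqref{BTV}, it suffices to observe that
$$\frac{b_{2s}b_{2s+4}}{b_{2s+2}^2}=\Big(1+\frac2{n-2+2s}\Big)\Big(1+\frac2{n-6-2s}\Big)>1+\frac4{n-4}>\frac98\ge\frac{(s+1)^2}{s(s+2)}.$$
This is the positivity of the determinant.
\end{proof}

\begin{step}\label{scalar}
For $26\le n\le29$, the matrix with indices $\{4,6\}$ associated with $\mathsf S_2$ is positive definite.
\end{step}

\begin{proof}[Proof of Step \ref{scalar}]
Let $e_j:=P(1+r^2)^{j-n/2}$, so that $PU=e_1$ and $r^2PU=e_2-e_1$. A direct computation gives
$$Ae_j=2(j+1)(n-2j)e_{j-1}-4j(n+1-j)e_{j-2}.$$
Since $e_0,\dots,e_3\in\D$, we deduce that
$$A^{-1}e_1=\frac{e_2+\frac{2(n-1)}{n-2}(e_1+2e_0)}{6(n-4)},\qquad A^{-1}(e_2-e_1)=\frac{e_3+4(n+6)A^{-1}e_1}{8(n-6)}.$$
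The integrals $I_{i+j}:=\int e_ie_j$ satisfy $I_2=b_6$ and $I_{k+1}/I_k=\frac{2(n-k-1)}{n-2k-6}$. Thus
\begin{gather*}
J_{44}=\frac{I_3+\frac{2(n-1)}{n-2}(I_2+2I_1)}{6(n-4)},\\
J_{46}=\frac{I_4+4(n+6)J_{44}}{8(n-6)},\qquad J_{66}=\frac{I_5-I_4+4(n+6)J_{46}}{8(n-6)}.
\end{gather*}
So \eqref{BS} expresses each $B_{st}/b_6$ as an explicit rational number. With an error less than $0.01$, the values are:
$$\begin{array}{c|cccc}
n&26&27&28&29\\ \hline
B_{44}/b_6&4.22&3.97&3.74&3.54\\
B_{46}/b_6&22.04&19.97&18.23&16.74\\
B_{66}/b_6&138.28&119.42&104.38&92.18
\end{array}$$
In each case $B_{44}B_{66}/B_{46}^2>1.15>\frac{25}{24}$. Hence the determinant $96B_{44}B_{66}-100B_{46}^2$ is positive.
\end{proof}

\begin{step}\label{three}
The matrix with indices $\{2,4,6\}$ associated with $\mathsf T_2$ is positive definite for $26\le n\le29$. Its determinant is negative for $n\ge30$.
\end{step}

\begin{proof}[Proof of Step \ref{three}]
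With $\beta_k:=b_{2k}/b_4$, the matrix is $4b_4$ times
$$\big((i+j)(n+2ij)\beta_{i+j}\big)_{1\le i,j\le3}.$$
By \eqref{bk}, the Schur complement of the first entry of the latter is
$$\frac1{n-8}\begin{pmatrix}\frac12\beta_4q_1&\beta_5q_2\\[2pt] \beta_5q_2&\frac{2\beta_5q_3}{(n-10)(n-14)}\end{pmatrix},$$
where
\begin{gather*}
q_1=-n^2+54n-152,\qquad q_2=-n^2+68n-192,\\
q_3=-n^4+88n^3-460n^2-5760n+18432.
\end{gather*}
Since $\beta_5/\beta_4=\frac{n+6}{n-12}$, the determinant has the sign of
\begin{multline*}
(n-12)q_1q_3-(n+6)(n-10)(n-14)q_2^2\\
=-384(n-2)(n-3)\big(n^3-42n^2+416n-1152\big).
\end{multline*}
The cubic factor is increasing for $n\ge22$. It equals $-21$ at $n=29$ and $528$ at $n=30$. Finally, $q_1>0$ for $26\le n\le29$.
\end{proof}

\section{Proof of Theorem \ref{upper}}\label{s5}

Fix $r_0>0$ such that the closed $r_0$-neighborhood of $K$ is compact. If $n\ge30$, we also require that the Weyl tensor does not vanish on it. If the theorem fails, there are sets $\Gamma_\al$, solutions $\tilde u_\al\ge m$ and points $x_\al'\in K\setminus\Gamma_\al$ such that
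$$d_\al^a\,\tilde u_\al(x_\al')\to+\infty,\qquad\hbox{where }d_\al:=\tfrac12\min\{r_0,d_g(x'_\al,\Gamma_\al)\}.$$
Let $x_\al$ maximize $(d_\al-d_g(x,x_\al'))^a\tilde u_\al(x)$ on the closed ball of center $x'_\al$ and radius $d_\al$. Set $\mu_\al:=\tilde u_\al(x_\al)^{-1/a}$. Then $(d_\al-d_g(x_\al,x'_\al))/\mu_\al\to+\infty$. For each $R$, it follows that the ball of center $x_\al$ and radius $R\mu_\al$ eventually misses $\Gamma_\al$, and that $\tilde u_\al\le(1+o(1))\tilde u_\al(x_\al)$ on it.

In a normalized chart at $x_\al$, set $u_\al(y):=\mu_\al^a\tilde u_\al(\mu_\al y)$. These functions converge in $C^2_{loc}(\rr^n)$ to an entire solution with maximum $1$ at the origin, that is, to $U$. Moreover $u_\al\ge cm\mu_\al^a$ on a ball of radius $c/\mu_\al$, off the singular set. Take
$$\rho_\al:=\Lambda\mu_\al^{-1/2},\qquad\sigma_\al:=\rho_\al^{-2},$$
with $\Lambda$ a large constant. Then \eqref{H0}, \eqref{H1} and \eqref{H2} hold with $z=(0,1)$. Proposition \ref{sign} gives $H\in\V\setminus\{0\}$ with $\partial_\lambda F_H(0,1)\ge0$.

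For $n\le29$, this contradicts Proposition \ref{form}. For $n\ge30$, the quadratic part of $H_\al$ stays away from $0$, because it determines the Weyl tensor at $x_\al$. Hence $H\in\V_2$, which contradicts Proposition \ref{homog}.\qed

\section{Proof of Theorems \ref{alt} and \ref{main}}\label{s6}

Let $u$ be as in Theorem \ref{alt}. In a normalized chart at $x_0$, set
$$v(t,\vartheta):=e^{-at}u(e^{-t}\vartheta),\qquad\vartheta\in\sn.$$
A bar denotes the mean over $\sn$. Since $v$ is bounded, Harnack's inequality and Schauder estimates give $v\asymp\bar v(t)$ and $|\nabla^jv|\le C_j\bar v(t)$ on $[t-1,t+1]\times\sn$. Therefore
\begin{equation}\label{cyl}
v_{tt}-\Delta_{\sn}v-a^2v+n(n-2)v^p=O(e^{-2t}\bar v),
\end{equation}
and
\begin{equation}\label{avg}
\bar v''=(a^2+q)\bar v,\qquad|q|\le C(\bar v^{p-1}+e^{-2t}).
\end{equation}
The Pohozaev integral
$$\mathcal P(t):=\overline{v_t^2-|\nabla_\vartheta v|^2-a^2v^2+(n-2)^2v^{p+1}}$$
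satisfies $\mathcal P'=O(e^{-2t})$ by \eqref{cyl}.

If $\liminf_{t\to\infty}\bar v>0$, the singularity is Fowler by Proposition \ref{fowler} in the Appendix. If $\bar v\to0$, then \eqref{avg} and the maximum principle give $\bar v=O(e^{-(a-\epsilon)t})$, that is $u=O(|x|^{-\epsilon})$, for all $\epsilon>0$. In that case $u$ solves the equation across $0$ in the sense of distributions, and the singularity is removable by elliptic regularity. It remains to exclude the case
$$0=\liminf_{t\to\infty}\bar v<\limsup_{t\to\infty}\bar v,$$
which we assume from now on. Then $\mathcal P$ tends to $0$ along a sequence, so
\begin{equation}\label{Pzero}
\mathcal P(t)=O(e^{-2t}).
\end{equation}

\begin{step}\label{necks}
There is an increasing sequence $(t_j)$ such that $\ell_j:=t_{j+1}-t_j\to+\infty$ and
\begin{equation}\label{neck}
v\asymp e^{-a(t-t_j)}+e^{-a(t_{j+1}-t)}\quad\hbox{on }[t_j,t_{j+1}]\times\sn.
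\end{equation}
\end{step}

\begin{proof}[Proof of Step \ref{necks}]
Fowler solutions have a negative Pohozaev integral. By \eqref{Pzero}, every nonzero limit of translates $v(\tau_\al+\cdot)$, with $\tau_\al\to+\infty$, thus corresponds to some $U_z$. After a translation in $t$ we may take $z=(\xi,1)$, and the bound on $v$ forces $|\xi|\le C$. The corresponding profiles $V$ satisfy, uniformly in $\xi$, $V\asymp e^{-a|t|}$ and $V_t/V\to\mp a$ as $t\to\pm\infty$. So, for small $\eta>0$, each mean $\bar V$ takes the value $\eta$ exactly twice, with nonzero derivative.

Fix such an $\eta<\limsup\bar v$, so small that $|q|\le a^2/2$ whenever $\bar v\le\eta$ and $t$ is large. By compactness, the large solutions of $\bar v=\eta$ form a sequence $t_1<s_1<t_2<\cdots$, where $s_j-t_j$ is bounded, $t_{j+1}-s_j\to+\infty$, and $\bar v<\eta$ on $(s_j,t_{j+1})$. On this last interval $\bar v''\ge\frac{a^2}4\bar v$. Hence
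$$\bar v\le\eta\big(e^{-a(t-s_j)/2}+e^{-a(t_{j+1}-t)/2}\big)$$
there, and $\int_{s_j}^{t_{j+1}}|q|\le C$.

Let $\tau_j$ be the minimum point of $\bar v$ in $(s_j,t_{j+1})$. On $[\tau_j,t_{j+1}]$, the function $\zeta:=\bar v'/\bar v\ge0$ solves $(\zeta-a)'=q-(\zeta+a)(\zeta-a)$. Thus $|\zeta-a|'\le|q|-a|\zeta-a|$, and $\int|\zeta-a|\le C$. This gives $\bar v\asymp e^{-a(t_{j+1}-t)}$ on $[\tau_j,t_{j+1}]$. In the same way, $\bar v\asymp e^{-a(t-t_j)}$ on $[t_j,\tau_j]$. The two expressions are comparable at $\tau_j$, and \eqref{neck} follows.
\end{proof}

\begin{step}\label{jump}
Along a subsequence, $\ell_j-\ell_{j-1}\to+\infty$.
\end{step}

\begin{proof}[Proof of Step \ref{jump}]
Any limit of $v(\tau_j+\cdot)/\bar v(\tau_j)$ corresponds to a positive harmonic function on $\rr^n\setminus\{0\}$. By B\^ocher's theorem it is a combination of $e^{\pm at}$. Since $\bar v'(\tau_j)=0$, it is $\cosh(at)$. Therefore
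$$-\mathcal P(\tau_j)=(a^2+o(1))\,\bar v(\tau_j)^2\asymp e^{-a\ell_j}.$$
With \eqref{Pzero}, this gives $a\ell_j\ge2t_j-C$. Since $t_j/j\to+\infty$, we get $\ell_j/j\to+\infty$. So the increments of $(\ell_j)$ are not bounded above.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{alt}]
We work along the subsequence of Step \ref{jump}. For a suitable constant $c>0$ and $\mu_j:=ce^{-t_j}$, the functions $u_j:=\mu_j^au(\mu_j\cdot)$ converge in $C^2_{loc}(\rr^n\setminus\{0\})$ to some $U_z$ with $z=(\xi,1)$. By \eqref{neck},
\begin{align*}
u_j&\asymp1+e^{-a\ell_j}|y|^{2-n}&&\hbox{for }e^{-\ell_j}\le|y|\le1,\\
u_j&\asymp|y|^{2-n}+e^{-a\ell_{j-1}}&&\hbox{for }1\le|y|\le e^{\ell_{j-1}}.
\end{align*}
Take $\sigma_j:=e^{-\ell_j/2}$ and $\rho_j:=\Lambda e^{\ell_{j-1}/2}$, with $\Lambda$ a large constant. Then \eqref{H1} and \eqref{H2} hold. So does \eqref{H0}, since $\mu_j\rho_j^2=c\Lambda^2e^{-t_{j-1}}$, and $\sigma_j\rho_j\to0$ by Step \ref{jump}.

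Proposition \ref{sign} gives $H\ne0$ with $z\cdot\nabla F_H(z)\ge0$. Here the chart does not depend on $j$. So $H$ is a multiple of the first nonzero Taylor term of a fixed tensor, and it is homogeneous. This contradicts Proposition \ref{homog}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On a small ball around $x_0$, choose $\phi>0$ with $L_g\phi=0$. Then $u/\phi$ is positive and superharmonic for the metric $\phi^{p-1}g$ in the punctured ball. A point has zero capacity, so the minimum principle gives $u\ge m>0$ near $x_0$. We apply Theorem \ref{upper} in a neighborhood of $x_0$ with $\Gamma=\{x_0\}$, and then Theorem \ref{alt}.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{s7}

In this section $n\ge30$, so that $\kappa\ge7$ and $1<p<2$. We add bubbles one at a time by means of the following result.

\begin{prop}\label{glue}
Let $B\subset\rr^n$ be a ball, and let $g$ be a smooth metric on $\rr^n$ that is Euclidean on a ball $D\Subset B$ with center $x_*$. Let $u_0\in C^\infty(\overline B)$ be positive on $\overline B$ and solve \eqref{Y}. Assume that $L_g-n(n+2)u_0^{p-1}$ has trivial kernel in $H^1_0(B)$. Then, for small $\mu>0$, there are smooth metrics $g_\mu$, equal to $g$ outside $D$, and solutions $u_\mu$ of \eqref{Y} on $(B,g_\mu)$ such that, as $\mu\to0$,
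$$g_\mu\to g\hbox{ in }C^\infty,\qquad u_\mu\to u_0\hbox{ in }C^2_{loc}(B\setminus\{x_*\}),\qquad\sup_Du_\mu\to+\infty.$$
\end{prop}

To prove it, we take $x_*=0$ and set $\beta:=n(n-2)^2u_0(0)\int U^p>0$. The center and the scale of the bubble will be prescribed. The $n+1$ balancing conditions will be solved by varying the metric.

\begin{step}\label{family}
There are $\tau_0\in\rr^{n+1}$ and a linear family $(H_\tau)_{\tau\in\rr^{n+1}}$ in $\V$, of degree at most $6$, such that $\Phi(\tau):=\nabla F_{H_\tau}(0,1)$ satisfies $\Phi(\tau_0)=(0,\beta)$ and has an invertible differential at $\tau_0$.
\end{step}

\begin{proof}[Proof of Step \ref{family}]
Fix $T\in\mathsf T_2\setminus\{0\}$ and let $Q:=r^2T\in\V_2$. For $e\in\rr^n$, set
$$Q^e:=(e\cdot y)Q-\frac1{n+1}\big(y\otimes Qe+Qe\otimes y+|y|^2\partial_eQ\big).$$
Using $\dv Q=0$ and $(\partial_eQ)y=-Qe$, one checks that $Q^e\in\V_3$ and $\dv Q^e=0$. So the restriction of $Q^e$ to $\sn$ lies in $\mathsf T_3$. We apply the identity $\int_{\sn}\partial_eG=(n+4)\int_{\sn}(e\cdot y)G$, valid for $G$ homogeneous of degree $5$, to $G=(e\cdot y)|Q|^2$. It gives
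\begin{equation}\label{cartan}
\int_{\sn}(e\cdot y)\,Q\cdot Q^e=\frac1{2(n+1)}\int_{\sn}\big((n-2)(e\cdot y)^2+|e|^2\big)|Q|^2,
\end{equation}
which is positive for $e\ne0$.

Let $H^0=(x_2r^2+x_4r^4+x_6r^6)T$ satisfy $\partial_\lambda F_{H^0}(0,1)>0$. By Proposition \ref{form}, this holds for a nonempty open set of $x=(x_2,x_4,x_6)$. For $\tau=(e,t)$, set $H_\tau:=tH^0+Q^e$. This tensor is divergence-free, and $H_\tau\nabla U_{(\xi,1)}=O(|\xi|)$ in $L^2$. Hence
$$F_{H_\tau}(\xi,1)=-\frac{c_n}4\int|\partial H_\tau|^2U_{(\xi,1)}^2+O(|\xi|^2).$$
By parity, $\nabla_\xi F_{H_\tau}(0,1)=t\,\mathcal Le$, where $\mathcal Le:=\frac{c_n}2\int(\partial H^0\cdot\partial Q^e)\nabla(U^2)$.

For spherical harmonics $Y_1,Y_2,Y_3$ of degrees $1,2,3$, we have
$$\int_{\sn}Y_1\nabla Y_2\cdot\nabla Y_3=\frac{\Lambda_2+\Lambda_3-\Lambda_1}2\int_{\sn}Y_1Y_2Y_3=(2n+2)\int_{\sn}Y_1Y_2Y_3.$$
So $e\cdot\mathcal Le$ is the product of \eqref{cartan} and
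$$\frac{c_n}2\sum_{s=2,4,6}x_s(3s+2n+2)\int_0^\infty r^{s+n}(U^2)'\,dr.$$
This is a nontrivial linear form in $x$, and we choose $x$ outside its kernel. Then $\mathcal L$ is invertible. Since $\Phi(0,t)=(0,t^2\partial_\lambda F_{H^0}(0,1))$, the claim holds with $\tau_0=(0,t_0)$ for a suitable $t_0>0$.
\end{proof}

From now on $\tau$ ranges over a small closed ball around $\tau_0$, on which $\Phi$ is a diffeomorphism, and all estimates are uniform in $\tau$. Let $\eta\in C_c^\infty(D)$, with $0\le\eta\le1$, be equal to $1$ near $0$. We set $\delta:=\mu^\kappa$, so that $\delta^2=\mu^a$, and
$$g_{\mu,\tau}:=\exp\big(\delta\,\eta(x)H_\tau(x/\mu)\big)\hbox{ in }D,\qquad g_{\mu,\tau}:=g\hbox{ outside }D.$$
Then $g_{\mu,\tau}-g=O(\mu^{\kappa-6})$ in every $C^k$. In the variable $y=x/\mu$, the tensors $\delta\eta(\mu y)H_\tau(y)$ satisfy \eqref{hyp} whenever $\mu\to0$ and $\tau$ converges. By the implicit function theorem, \eqref{Y} has a solution $b=b_{\mu,\tau}$ on $(B,g_{\mu,\tau})$ with the boundary values of $u_0$. It depends continuously on $\tau$ and tends to $u_0$ in $C^2(\overline B)$. Let
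$$V:=U_{(0,\mu)},\qquad Y_i:=\eta V^{p-1}\mu\,\partial_{z_i}U_z\big|_{z=(0,\mu)}\quad(1\le i\le n+1).$$

\begin{step}\label{LS}
For small $\mu$ there are $\phi\in H_0^1(B)$ and $c\in\rr^{n+1}$, continuous in $\tau$, such that $\|\phi\|+|c|\le C\delta$ and such that $u:=b+\eta V+\phi$ solves
\begin{equation}\label{proj}
L_{g_{\mu,\tau}}u-n(n-2)u_+^p=\sum c_iY_i\quad\hbox{in }B.
\end{equation}
\end{step}

\begin{proof}[Proof of Step \ref{LS}]
This is the usual reduction around the sum of a solution and a bubble, see Robert--V\'etois \cite{RV}. We first check that $L_{g_{\mu,\tau}}-n(n+2)(b+\eta V)^{p-1}$ is uniformly invertible from $\{\phi\in H^1_0(B):\int Y_i\phi=0\hbox{ for all }i\}$ to its dual. Otherwise there are $\phi_\mu$ of norm $1$ in this space whose images tend to $0$. Their weak limit lies in the kernel of $L_g-n(n+2)u_0^{p-1}$, so it vanishes. The weak limit of $\mu^a\phi_\mu(\mu\,\cdot)$ is mapped by $A$ into $U^{p-1}\ker A$, so it lies in $\ker A$, and it vanishes by orthogonality. Hence $\int_B(1+V^{p-1})\phi_\mu^2\to0$. Testing with $\phi_\mu$ gives $\|\phi_\mu\|\to0$, a contradiction.

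Next, let $I(b,t):=(b+t)_+^p-b^p-t_+^p$ for $b>0$ and $t\in\rr$. As $1<p<2$,
\begin{equation}\label{I}
|\partial_tI|\le pb^{p-1},\qquad|I|\le Cb|t|^{p-1},\qquad|I|\le C(b|t|)^{p/2}.
\end{equation}
The last bound gives
\begin{equation}\label{Inorm}
\|I(b,\eta V)\|_{2n/(n+2)}\le C\mu^{(n+2)/4}|\ln\mu|=o(\delta).
\end{equation}
By \eqref{Lk}, $L_{g_{\mu,\tau}}(\eta V)-n(n-2)(\eta V)^p$ is $O(\delta)$ in $H^{-1}(B)$. So $b+\eta V$ solves the equation up to an error $O(\delta)$. On the ball of radius $C\delta$ in $H^1_0(B)$, the nonlinear remainder has Lipschitz constant $O(\delta^{p-1})$. The contraction principle concludes.
\end{proof}

\begin{step}\label{mult}
Let $\mathcal M$ be the positive definite matrix with entries $\int U^{p-1}\partial_{z_i}U\,\partial_{z_j}U$. Then, uniformly in $\tau$,
$$\delta^{-2}\mathcal Mc\to\tfrac12\big(\Phi(\tau)-(0,\beta)\big)\quad\hbox{as }\mu\to0.$$
\end{step}

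\begin{proof}[Proof of Step \ref{mult}]
It suffices to argue along sequences with $\mu\to0$ and $\tau$ convergent. Set $\tilde v:=\eta V+\phi$ and $v:=\eta\tilde v$. We extend $v$ by $0$, and the metric by the Euclidean one, outside $D$. Then
$$L_{g_{\mu,\tau}}v-n(n-2)v_+^p=\eta\sum c_iY_i+n(n-2)\eta I(b,\tilde v)+\mathcal R,$$
where $\mathcal R:=[L_{g_{\mu,\tau}},\eta]\tilde v+n(n-2)(\eta-\eta^p)\tilde v_+^p$. By Step \ref{LS}, \eqref{I} and \eqref{Inorm}, each of the three terms is $O(\delta)$ in $L^{2n/(n+2)}$.

We pass to the variable $y=x/\mu$, multiplying $v$ and $\phi$ by $\mu^a$ and the equation by $\mu^{a+2}$, and we keep the same letters. This preserves the norms of $\D$ and $\D'$, and $v\to U$ in $\D$. The term $\mathcal R$ is supported where $|y|\asymp1/\mu$. The middle term becomes $n(n-2)\eta I(\delta^2b,\eta U+\phi)$, and by \eqref{I} it is bounded by
$$C\delta^2\big(U^{p-1}+|\phi|^{p-1}\big)\mathbf 1_{\{|y|\le C/\mu\}}.$$
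After division by $\delta$, both terms therefore converge weakly to $0$. The first term, divided by $\delta$, converges along a subsequence to an element of $U^{p-1}\ker A$. So Proposition \ref{expand} applies, with some $z_\mu\to(0,1)$.

We pair the three terms with $\nabla_zU_{z_\mu}$. The first gives $(\mathcal M+o(1))c$. The term $\mathcal R$ gives $O(\delta\mu^a)=o(\delta^2)$. For the middle term, H\"older's inequality gives
$$\int_{|y|\le C/\mu}|\phi|^{p-1}U\le C\delta^{p-1}|\ln\mu|\to0.$$
Moreover $\delta^{-2}I(\delta^2b,\eta U+\phi)\to pu_0(0)U^{p-1}$ almost everywhere along a subsequence. By generalized dominated convergence, the middle term contributes
$$\delta^2\Big(n(n+2)u_0(0)\int U^{p-1}\nabla_zU+o(1)\Big)=\delta^2\big(\tfrac12(0,\beta)+o(1)\big).$$
The claim now follows from Proposition \ref{expand}.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{glue}]
By Steps \ref{family} and \ref{mult} and the Brouwer degree, for each small $\mu$ there is $\tau$ with $c=0$. Let $g_\mu$ and $u_\mu$ be the corresponding metric and solution of \eqref{proj}. The operator $L_{g_\mu}$ has the positive strict supersolution $b$, so it satisfies the maximum principle on $B$. As $u_\mu=u_0>0$ on $\partial B$, standard regularity theory shows that $u_\mu$ is positive and smooth in $B$.

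Away from $0$, we have $u_\mu\to u_0$ locally in $H^1$. In particular $u_\mu^{p-1}$ converges locally in $L^{n/2}$ there, and elliptic estimates give convergence in $C^2_{loc}$. Finally, $\mu^au_\mu(\mu\,\cdot)\to U$ in $L^{p+1}_{loc}$, so $\sup_Du_\mu\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For $j\ge1$, let $D_j$ be the ball of center $(2^{-j},0,\dots,0)$ and radius $2^{-j-2}$. These balls are disjoint. We start from the Euclidean metric $g_0$ and from $u_0=U$ on $B_{R_0}$, with $R_0=2$.

Suppose that $u_{j-1}$ solves \eqref{Y} on $(B_{R_{j-1}},g_{j-1})$, where $R_{j-1}>1$ and $g_{j-1}$ is Euclidean outside $D_1\cup\dots\cup D_{j-1}$. The Dirichlet eigenvalues of the linearized operator on $B_R$ decrease strictly with $R$. So we can choose $R_j\in(1,R_{j-1})$ such that none of them is zero. Proposition \ref{glue} then yields a metric $g_j$, equal to $g_{j-1}$ outside $D_j$, a solution $u_j$ on $B_{R_j}$ and a point $x_j\in D_j$ such that
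$$\|g_j-g_{j-1}\|_{C^j}+\|\ln u_j-\ln u_{j-1}\|_{C^2(\overline{B_1}\setminus D_j)}\le2^{-j-1},\qquad u_j(x_j)\ge j\sup_{x\in D_j}\varphi(|x|).$$
The metrics $g_j$ converge in $C^\infty$. Their limit $g$ is Euclidean to infinite order at $0$, since each $g_j$ is Euclidean near $0$. The functions $u_j$ converge in $C^2_{loc}(B_1\setminus\{0\})$ to a positive solution $u$ of \eqref{Y}, and $u(x_j)\ge e^{-1}j\,\varphi(|x_j|)$.
\end{proof}

\section{Appendix}

The passage from two-sided bounds to Fowler asymptotics is due to \cite{KMPS} in the flat case and to Marques \cite{M} for general metrics. We include a short proof that does not depend on the dimension. The notation is that of Section \ref{s6}.

\begin{prop}\label{fowler}
If $v\asymp1$, then $u$ has a Fowler singularity at $x_0$.
\end{prop}

\begin{proof}
By \cite{CGS}, all limits of translates of $v$ are positive periodic solutions of \eqref{ode}. Hence $v-\bar v\to0$ uniformly. Let $N(t)$ be the norm of $v-\bar v$ in $L^2(\sn)$. We multiply \eqref{cyl} by $v-\bar v$ and use that the first nonzero eigenvalue of $\sn$ is $n-1$. Wherever $N>0$, this gives
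$$N''\ge(G-o(1))N-Ce^{-2t},\qquad G:=\tfrac{n^2}4-n(n+2)\bar v^{p-1}.$$

For a positive periodic solution $w$ of \eqref{ode}, the functions $y_\pm:=e^{\pm t}(aw\pm w')$ are positive and independent solutions of $y''=(\frac{n^2}4-n(n+2)w^{p-1})y$. Thus $y_\gamma:=y_+^{(1-\gamma)/2}y_-^{(1+\gamma)/2}$ satisfies
$$\frac{y_\gamma''}{y_\gamma}=\frac{n^2}4-n(n+2)w^{p-1}-\frac{1-\gamma^2}4\Big(\frac{y_+'}{y_+}-\frac{y_-'}{y_-}\Big)^2,$$
and the square does not vanish. Now define $y_\gamma$ by the same formula with $\bar v$ in place of $w$, for $\gamma=0$ and $\gamma=\frac12$. By compactness of the translates, there is $c>0$ such that $y_\gamma\asymp e^{-\gamma t}$ and $y_\gamma''\le(G-c)y_\gamma$ for $t\ge t_*$, with $t_*$ large.

For $\Lambda$ large, $\zeta:=N-\Lambda y_{1/2}$ is negative at $t_*$ and satisfies $\zeta''\ge(G-\frac c2)\zeta$ wherever it is positive. So $\zeta/y_0$, which tends to $0$, has no positive maximum. This proves that $N=O(e^{-t/2})$. By interpolation with the gradient bound, $v-\bar v$ decays exponentially in the uniform norm.

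It follows that $\bar v$ solves \eqref{ode} up to an error $O(N^2+e^{-2t})=O(e^{-t})$. Its energy $\bar v'^2-a^2\bar v^2+(n-2)^2\bar v^{p+1}$ therefore converges, at rate $e^{-t}$, to the energy of a positive periodic solution. If this solution is constant, it is the nondegenerate minimum of the energy, and $\bar v$ converges to it at rate $e^{-t/2}$. Otherwise we use action-angle coordinates near the closed orbit. The angle has derivative equal to a constant plus $O(e^{-t})$, so $\bar v=w+O(e^{-t})$ for one periodic solution $w$.

Finally, the conformal factor of the chart and the ratio $d_g(x,x_0)/|x|$ are both $1+O(|x|)$. So the estimate transfers to the original metric.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} A. Ambrosetti and A. Malchiodi, \emph{A multiplicity result for the Yamabe problem on $S^n$}, J. Funct. Anal. 168 (1999), 529--561.
\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
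\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.
\bibitem{B1} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007), 541--576.
\bibitem{B2} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008), 951--979.
\bibitem{BM} S. Brendle and F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009), 225--250.
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.
\bibitem{CA} H. Cheikh Ali, \emph{The second best constant for the Hardy-Sobolev inequality on manifolds}, arXiv preprint, June 2020.
\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{Local behavior of singular positive solutions of semilinear elliptic equations with Sobolev exponent}, Duke Math. J. 78 (1995), 315--334.
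\bibitem{DHR} O. Druet, E. Hebey and F. Robert, \emph{Blow-up theory for elliptic PDEs in Riemannian geometry}, Princeton University Press, 2004.
\bibitem{HXZ} Z.-C. Han, J. Xiong and L. Zhang, \emph{Asymptotic behavior of solutions to the Yamabe equation with an asymptotically flat metric}, J. Funct. Anal. 285 (2023).
\bibitem{KMS} M. A. Khuri, F. C. Marques and R. M. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009), 143--196.
\bibitem{KMPS} N. Korevaar, R. Mazzeo, F. Pacard and R. Schoen, \emph{Refined asymptotics for constant scalar curvature metrics with isolated singularities}, Invent. Math. 135 (1999), 233--272.
\bibitem{LP} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.
\bibitem{M} F. C. Marques, \emph{Isolated singularities of solutions to the Yamabe equation}, Calc. Var. Partial Differential Equations 32 (2008), 349--371.
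\bibitem{RV} F. Robert and J. V\'etois, \emph{A general theorem for the construction of blowing-up solutions to some elliptic nonlinear equations via Lyapunov--Schmidt's finite-dimensional reduction}, in Concentration analysis and applications to PDE, Birkh\"auser, 2013, 85--116.
\bibitem{RO} M. A. Rubin and C. R. Ord\'o\~nez, \emph{Eigenvalues and degeneracies for $n$-dimensional tensor spherical harmonics}, J. Math. Phys. 25 (1984), 2888--2894.
\bibitem{TZ} S. D. Taliaferro and L. Zhang, \emph{Arbitrarily large solutions of the conformal scalar curvature problem at an isolated singularity}, Proc. Amer. Math. Soc. 131 (2003), 2895--2902.
\bibitem{XZ} J. Xiong and L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in dimension 6}, Int. Math. Res. Not. IMRN 2022, 9571--9597.
\end{thebibliography}

\end{document}
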